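\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\sfh}{\mathsf h}
\newcommand{\sfM}{\mathsf M}
\newcommand{\sfF}{\mathsf F}
\newcommand{\IC}{\mathbb C}
\newcommand{\IR}{\mathbb R}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\IH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\bw}{\mathbf w}
\newcommand{\bv}{\mathbf v}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Ad}{Ad}

\title[Monodromy of the Casimir connection at all parameters]
{Monodromy of the Casimir connection at all complex values of the parameter}
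\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L(\lambda)$ be an integrable highest weight module over a symmetrisable Kac--Moody algebra, and $\sfh$ any complex number. We prove that the flat sections of the Casimir connection with parameter $\sfh$ on $L(\lambda)$ form a module over Lusztig's quantum group at $q=\exp(\pi\sqrt{-1}\,\sfh)$, and that the equivariant monodromy is the quantum Weyl group action on this module. It is the Weyl module if $\sfh$ is not a negative rational number, and the dual Weyl module if $\sfh$ is not a positive rational number. This extends a theorem of Appel and Toledano Laredo from formal $\sfh$ to the whole complex plane. We also prove their conjecture that the formal equivalence specialises to all non--rational $\sfh$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

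\subsection{}
Let $\g$ be a complex symmetrisable Kac--Moody algebra, with Cartan subalgebra $\h$, positive roots $\Phi_+$ and Weyl group $W$. Every $\g$--module $V$ in category $\cO$ carries the normally ordered Casimir connection
\begin{equation}\label{eq:cas}
\nabla=d-\sfh\sum_{\alpha\in\Phi_+}\frac{d\alpha}{\alpha}\,\cK_\alpha,
\qquad \cK_\alpha=\sum_a e^{(a)}_{-\alpha}e^{(a)}_\alpha,
\end{equation}
where $\{e^{(a)}_{\pm\alpha}\}$ are dual bases of $\g_{\pm\alpha}$. It was found by De Concini (unpublished) and in \cite{MT,FMTV}, and is flat for all $\sfh$. If $V$ is integrable, parallel transport and an abelian correction give an action of the braid group $\mathcal B_W$ on $V$, called the {\it equivariant monodromy} \cite{AT}.

De Concini and Toledano Laredo conjectured that this action is given by quantum Weyl group operators. For a formal parameter $\sfh$, this was proved by Toledano Laredo for semisimple $\g$ \cite{T1,T2,T3}, and by Appel and Toledano Laredo in general \cite{AT}. The latter authors then treated pure braid groups and non--integrable modules, again formally \cite{AT2}.

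\subsection{}
The monodromy is an entire function of $\sfh$, and one would like to know it at a given complex number. For finite--dimensional $V$, the formal theorem describes it for generic $\sfh$ (see \cite{EV} for applications), but it does not locate the exceptional values. It is conjectured in \cite[\S1.2]{AT} that the formal equivalence specialises to every $\sfh\notin\IQ$. At rational $\sfh$ the quantum parameter is a root of unity, and a $\g$--module can have several non--isomorphic quantum analogues.

\subsection{}\label{ss:main}
We determine the equivariant monodromy for every $\sfh$. Put $\iota=\sqrt{-1}$ and $q=e^{\pi\iota\sfh}$. Let $U_q\g$ be Lusztig's quantum group with divided powers, $V_q(\lambda)$ its Weyl module with highest weight $\lambda$, and $V_q(\lambda)^\vee$ the dual Weyl module. Let $\Sol_\sfh(V)$ be the space of flat sections of $\nabla$ on the fundamental chamber.

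\begin{theorem}
Let $\sfh\in\IC$, and let $V$ be an integrable $\g$--module in category $\cO$.
\begin{enumerate}
\item $\Sol_\sfh(V)$ is a $U_q\g$--module, functorially in $V$. The divided powers $E_i^{(r)},F_i^{(r)}$ act by entire functions of $\sfh$, equal to $e_i^r/r!$, $f_i^r/r!$ at $\sfh=0$.
\item The equivariant monodromy of $\nabla$ is the quantum Weyl group action of $\mathcal B_W$ on this module.
\item For any dominant integral weight $\lambda$,
\[
\Sol_\sfh(L(\lambda))\cong
\begin{cases}
V_q(\lambda)&\text{if }\sfh\notin\IQ_{<0},\\
V_q(\lambda)^\vee&\text{if }\sfh\notin\IQ_{>0}.
\end{cases}
\]
\end{enumerate}
\end{theorem}

For $\sfh\notin\IQ$ both cases apply, and the module is irreducible. For rational $\sfh$ the distinction is necessary: we show in \ref{ss:sharp} that the monodromy is not determined by $q$. The sign of a rational parameter plays a similar role for affine Lie algebras \cite{KL} and rational Cherednik algebras \cite{GGOR}.

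The proof does not use the formal theorem. In Section \ref{s:formal} we identify the equivalence of \cite{AT} with the Taylor series of our construction, and deduce the conjecture of \cite[\S1.2]{AT}.

\subsection{}
The operators $E_i,F_i$ are matrix coefficients of the Stokes matrix $S$ of the dynamical KZ equation. The link between Stokes matrices and quantum groups goes back to Boalch's work on the semiclassical limit \cite{B}. Toledano Laredo obtained a twist from the dynamical KZ equation \cite{T3}, and Toledano Laredo and Xu showed that the resulting formal $R$--matrix is a Stokes matrix \cite{TX}. Xu proved the Yang--Baxter equation for such Stokes matrices \cite{X1}. For $\mathfrak{gl}_n$, he derived from them representations of the quantum group at numerical $q$ \cite{X2}, and expressed their limits by Gamma functions \cite{X3}. Section \ref{s:stokes} and \ref{ss:EF}--\ref{ss:rel} adapt these ideas to Kac--Moody algebras, with direct proofs.

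\subsection{}
Two further arguments handle rational $\sfh$. First, the divided powers are also matrix coefficients of $S$, now against a generic Verma module, and this shows that they have no poles. Second, a singular vector of weight $\nu$ in $\Sol_\sfh(L(\lambda))$ gives a solution of the dynamical KZ equation with no Stokes jumps. Up to an elementary factor, such a solution is a polynomial in $1/z$ of degree
\[
\tfrac{\sfh}{2}\left(|\lambda+\rho|^2-|\nu+\rho|^2\right).
\]
For $\nu\ne\lambda$ this forces $\sfh\in\IQ_{>0}$. The absence of jumps rests on an induction modelled on the proof of the Gabber--Kac theorem \cite[Thm.~9.11]{K}.

\subsection{Outline of the paper}
Section \ref{s:prelim} fixes conventions and describes the monodromy at a wall. Section \ref{s:stokes} studies the Stokes matrix. Section \ref{s:action} constructs the quantum group action, and Section \ref{s:sing} determines its singular vectors. Theorem \ref{ss:main} is proved in Section \ref{s:proof}, and compared with the formal theorem in Section \ref{s:formal}.

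\section{Flat sections of the Casimir connection}\label{s:prelim}

\subsection{Kac--Moody algebras}\label{ss:km}
We use the standard theory in \cite{K}. The realisation $(\h,\{\alpha_i\},\{h_i\})_{i\in I}$ is defined over $\IR$, and the invariant form satisfies $(\alpha_i,\nu)=d_i\,\nu(h_i)$ with $d_i\in\IZ_{>0}$. Let $\Phi$ be the set of roots and $Q_+=\sum_i\IZ_{\geqslant0}\alpha_i$, and define $t_\gamma\in\h$ by $\nu(t_\gamma)=(\nu,\gamma)$. Fix weights $\rho$ and $\omega_i$ with $\rho(h_j)=1$ and $\omega_i(h_j)=\delta_{ij}$. Set $c(\nu)=(\nu,\nu+2\rho)$.

For $\alpha\in\Phi\cup\{0\}$, let $\Omega_\alpha\in\g_\alpha\otimes\g_{-\alpha}$ be the canonical element, and let $\Omega=\sum_\alpha\Omega_\alpha$. If $V\in\cO$, the Casimir operator $C$ acts on the weight space $V[\nu]$ as $c(\nu)+2\sum_{\alpha>0}\cK_\alpha$. Its eigenvalues there have the form $c(\nu+\beta)$ with $\beta\in Q_+$. Moreover,
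\begin{equation}\label{eq:C}
2\Omega=\Delta(C)-C^{(1)}-C^{(2)},\qquad
\Delta(\cK_\alpha)=\cK_\alpha^{(1)}+\cK_\alpha^{(2)}+\Omega_\alpha+\Omega_{-\alpha}.
\end{equation}

Let $M^\vee(\lambda)$ be the contragredient of the Verma module $M(\lambda)$. It contains $L(\lambda)$, and can be realised on a fixed graded space with an action polynomial in $\lambda$. We call $\lambda$ {\it real} if $\lambda(h_i)\in\IR$ for all $i$. A {\it real module} is a submodule of $M^\vee(\lambda)$ for some real $\lambda$. The operator $C$ acts on it by $c(\lambda)$.

A module in $\cO$ is {\it $i$--integrable} if $f_i$ acts locally nilpotently. It is then a direct sum of {\it $i$--strings}. These have bases $v_0,\dots,v_m$, where $v_0$ is a weight vector, $e_iv_0=0$, $h_iv_0=mv_0$ and $v_k=f_i^kv_0/k!$.

\subsection{Quantum groups}\label{ss:qg}
For $x\in\IC$, set $q^x=e^{\pi\iota\sfh x}$, $q_i^x=q^{d_ix}$ and $[x]_i=(q_i^x-q_i^{-x})/(q_i-q_i^{-1})$. Put $K_i=q_i^{h_i}$, $E_i^{(r)}=E_i^r/[r]_i!$ and $F_i^{(r)}=F_i^r/[r]_i!$.

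By a $U_q\g$--module we mean a unital module over the specialisation $v\mapsto q$ of the $\IZ[v^{\pm1}]$--form of the modified quantum group \cite[Ch.~23, 31]{L}. It is graded by integral weights, and carries operators $E_i^{(r)},F_i^{(r)}$.

For $\lambda$ dominant integral, let $\mathbf V(\lambda)$ be the simple highest weight module over $\IQ(v)$. The divided powers generate from its highest weight vector a free $\IZ[v^{\pm1}]$--lattice \cite[\S19.3]{L}, whose specialisation is $V_q(\lambda)$. The module $V_q(\lambda)^\vee$ is the graded dual of $V_q(\lambda)$, with $E_i^{(r)},F_i^{(r)}$ acting by the transposes of $F_i^{(r)},E_i^{(r)}$. The bar involution identifies $V_q(\lambda)$ with $V_{q^{-1}}(\lambda)$, compatibly with weights and divided powers.

The quantum Weyl group operator $T_i$, denoted $T''_{i,1}$ in \cite[\S5.2]{L}, acts on vectors of weight $\nu$ by
\begin{equation}\label{eq:T}
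T_i=\sum_{b-a-c=\nu(h_i)}(-1)^bq_i^{b-ac}E_i^{(a)}F_i^{(b)}E_i^{(c)}.
\end{equation}

\subsection{Equivariant monodromy}\label{ss:mon}
Let $\cC=\{\mu\in\h_\IR\mid\alpha_i(\mu)>0\text{ for all }i\}$. For $V\in\cO$, let $\Sol_\sfh(V)$ be the direct sum over $\nu$ of the spaces of flat sections $\cC\to V[\nu]$ of \eqref{eq:cas}. Evaluation at a point identifies it with $V$. Parallel transport is entire in $\sfh$, so holomorphic and meromorphic families of operators on $\Sol_\sfh(V)$ are well defined. All analytic statements below refer to one weight space at a time. In particular, all sums over roots are finite.

Assume that $V$ is $i$--integrable, and let $\tilde s_i=\exp(e_i)\exp(-f_i)\exp(e_i)$. Continue a flat section $\psi$ of weight $\nu$ from $\mu$ to $s_i\mu$ along the path in $\mu+\IC h_i$ on which $\alpha_i=e^{\iota\theta}\alpha_i(\mu)$, $0\leqslant\theta\leqslant\pi$, and set
\begin{equation}\label{eq:M}
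(\sfM_i\psi)(\mu)=q^{(\nu,\alpha_i)}\,\alpha_i(\mu)^{\sfh(\nu,\alpha_i)}\,\tilde s_i\,\psi(s_i\mu).
\end{equation}
This section is flat, because $\Ad(\tilde s_i)$ maps $\cK_\alpha$ to $\cK_{s_i\alpha}$ for $\alpha\ne\alpha_i$, and maps $\cK_{\alpha_i}=d_if_ie_i$ to $\cK_{\alpha_i}+t_{\alpha_i}$. The operator $\sfM_i$ and its inverse are entire in $\sfh$.

Evaluation at $x_0\in\cC$ turns $\sfM_i$ into $\tilde s_i\cdot\mathcal P_i\cdot\exp(a_it_{\alpha_i})$, where $\mathcal P_i$ is parallel transport from $x_0$ to $s_ix_0$ and $a_i=\sfh(\pi\iota+\log\alpha_i(x_0))$. These are the generators of the equivariant monodromy of \cite[\S4.11]{AT}. The constants $a_i$ are arbitrary there, and changing them amounts to conjugation by an element of $\exp(\h)$.

\subsection{Solutions at a wall}\label{ss:wall}
Fix $p_i\in\h_\IR$ such that $\alpha_i(p_i)=0$ and the $\alpha_j(p_i)$, $j\neq i$, are positive and linearly independent over $\IQ$. On the line $p_i+xh_i/2$, the connection has a simple pole at $x=0$ with residue $\sfh\cK_{\alpha_i}$.

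If $V$ is $i$--integrable, the eigenvalues of $\cK_{\alpha_i}$ are integers. For $\sfh$ outside a discrete subset of $\IQ^\times$, there is therefore a unique fundamental solution $G_i(x)x^{\sfh\cK_{\alpha_i}}$ with $G_i$ holomorphic at $0$ and $G_i(0)=1$. It is holomorphic in $\sfh$, and its restriction to small $x>0$ defines an isomorphism
\[
\Psi_i\colon V\longrightarrow\Sol_\sfh(V).
\]

\begin{lemma}
For $\sfh\notin\IQ^\times$ and any $i$--string $v_0,\dots,v_m$,
\[
\sfM_i\Psi_iv_k=(-1)^{m-k}q_i^{(m-k)(k+1)}\Psi_iv_{m-k}.
\]
\end{lemma}
\begin{proof}
By \eqref{eq:M}, the restriction of $\sfM_i\Psi_i$ to the line is
\[
\tilde s_iG_i(-x)\tilde s_i^{-1}\cdot x^{\sfh\cK_{\alpha_i}}\cdot\tilde s_i\,q_i^{f_ie_i+h_i}.
\]
The first factor is $G_i(x)$ by uniqueness. Finally, $(f_ie_i+h_i)v_k=(m-k)(k+1)v_k$ and $\tilde s_iv_k=(-1)^{m-k}v_{m-k}$.
\end{proof}

\section{Stokes matrices}\label{s:stokes}

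\subsection{Canonical solutions}\label{ss:can}
Let $U,A$ be endomorphisms of a finite--dimensional space. Assume that $U$ is diagonalisable, that its eigenvalues have real differences, and that the block diagonal part $A_0$ of $A$ is scalar on each eigenspace of $U$. Consider
\begin{equation}\label{eq:ode}
Y'=(U+A/z)\,Y
\end{equation}
on the closed half--planes $\IH_\pm=\{z\neq0\mid0\leqslant\pm\arg z\leqslant\pi\}$, with powers of $z$ defined by this argument. The following is classical. We include a proof since the dependence on $A$ is essential.

\begin{proposition}\hfill
\begin{enumerate}
\item There is a unique solution $Y_\pm=H_\pm(z)z^{A_0}e^{zU}$ on $\IH_\pm$ with $H_\pm\to1$ as $z\to\infty$. It is holomorphic in $A$, and the convergence is locally uniform in $A$.
\item Let $S=Y_+(z)^{-1}Y_-(z)$, $z>0$, be the Stokes matrix. Then $S-1$ maps each eigenspace of $U$ to the sum of those with smaller eigenvalue.
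\item An operator which commutes with $U$ and $A$ commutes with $S$.
\end{enumerate}
\end{proposition}
\begin{proof}
A formal solution $\sum_kH_kz^{-k}\cdot z^{A_0}e^{zU}$ with $H_0=1$ is given by
\[
[U,H_{k+1}]=-kH_k-AH_k+H_kA_0.
\]
The off--diagonal blocks of this equation determine those of $H_{k+1}$. Its diagonal blocks are trivial for $k=0$. For $k\geqslant1$ they give the diagonal blocks of $H_k$ as those of $-(A-A_0)H_k/k$, which involve only the off--diagonal blocks of $H_k$. Thus $H_k$ exists and is polynomial in $A$.

Let $A$ vary in a bounded set, choose an integer $N>c>\|\operatorname{ad}A_0\|$, and put $H_\pm=(\sum_{k\leqslant N}H_kz^{-k})X$. The equation becomes $X'=[U+A_0/z,X]+RX$ with $R=O(z^{-N-1})$. It is implied by
\[
X(z)=1-\int_z^{z\pm\iota\infty}\Ad\left(e^{(z-w)U}(z/w)^{A_0}\right)\bigl(R(w)X(w)\bigr)\,dw .
\]
On the ray $w=z\pm\iota t$ we have $|w|\geqslant\max(|z|,t)$, and the operator $\Ad(\cdots)$ is $O(|w/z|^c)$. Consider the bounded continuous functions on $\{z\in\IH_\pm\mid|z|\geqslant r\}$ which are holomorphic in the interior. On this space the integral operator has norm $O(r^{-N})$. Iteration converges uniformly for large $r$, which gives existence and holomorphy.

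Suppose that $\Ad(z^{A_0}e^{zU})D\to1$ as $z\to+\infty$, for a constant matrix $D$. Then its diagonal blocks are the identity, and the blocks which raise the eigenvalue of $U$ vanish. This proves (2). If the limit is also $1$ as $z\to-\infty$, then $D=1$, which proves uniqueness. Uniqueness gives (3) for invertible operators, and adding a scalar gives it in general.
\end{proof}

\subsection{Systems of rank two}\label{ss:two}
The next formula is also classical \cite[Prop.~8]{BJL}. We derive it in our normalisation.

\begin{lemma}
Let $U=\operatorname{diag}(u+1,u)$ and $A=(a_{jk})$, and let $a,b$ be the eigenvalues of $a_{11}-A$. Then the lower left entry of $S$ is
\[
\frac{2\pi\iota\,a_{21}}{\Gamma(1-a)\Gamma(1-b)}.
\]
\end{lemma}
\begin{proof}
By holomorphy we may assume that $a_{21}\ne0$ and $\operatorname{Re}(a+b)>0$. The first column $(y_1,y_2)$ of $H_\pm$ satisfies $zy_1'=a_{12}y_2$ and $a_{21}y_1=zy_2'+(z+a+b)y_2$. Since $ab=-a_{12}a_{21}$, this gives $z^2y_2''+z(z+a+b+1)y_2'+(z+ab)y_2=0$. The solution with the required asymptotics is
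\[
y_2=a_{21}\int_0^\infty e^{-zs}\,{}_2F_1(1-a,1-b;1;s)\,ds,
\]
where the ray of integration lies below the real axis for $H_+$ and above it for $H_-$. The upper minus the lower boundary value of ${}_2F_1$ on $s>1$ is
\[
\frac{2\pi\iota\,(s-1)^{a+b-1}}{\Gamma(1-a)\Gamma(1-b)\Gamma(a+b)}\,\bigl(1+O(s-1)\bigr).
\]
Hence $(H_--H_+)_{21}$ is asymptotic to the stated constant times $e^{-z}z^{-a-b}$ as $z\to+\infty$. Compare with $H_-=H_+\Ad(z^{A_0}e^{zU})(S)$, noting that $a+b=a_{11}-a_{22}$.
\end{proof}

\subsection{An averaging lemma}\label{ss:avg}
The {\it propagator} of a matrix function $B$ is the solution of $\partial_t\,\cU(t,r)=B(t)\,\cU(t,r)$ with $\cU(r,r)=1$.

\begin{lemma}
Let $B,B_0$ be continuous on a compact interval $J$, with propagators $\cU,\cU_0$, and let $\|\cU_0\|\leqslant M$. Suppose that $B-B_0=P'$, where
\[
\|P\|\leqslant\epsilon,\qquad\int_J\|P\|\,(\|B\|+\|B_0\|)\leqslant\epsilon,\qquad\epsilon(1+M)\leqslant\tfrac12.
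\]
Then $\|\cU-\cU_0\|\leqslant(4M+3M^2)\,\epsilon$.
\end{lemma}
\begin{proof}
Differentiating $\cU_0(t,s)(1-P(s))\,\cU(s,r)$ in $s$ shows that $\cU(t,r)-\cU_0(t,r)$ equals
\[
P(t)\,\cU(t,r)-\cU_0(t,r)P(r)+\int_r^t\cU_0(t,s)\,(B_0P-PB)(s)\,\cU(s,r)\,ds.
\]
If $N=\sup\|\cU\|$, this has norm at most $\epsilon(M+N+MN)$. Hence $N\leqslant3M$, and the bound follows.
\end{proof}

\subsection{The dynamical KZ equation}\label{ss:dkz}
Let $V_1,V_2$ be real modules. On $V_1\otimes V_2$, the equations
\begin{align}
\partial_zY&=\left(\mu^{(1)}+\sfh\,\Omega/z\right)Y,\label{eq:dkz}\\
d_\mu Y&=\Bigl(z\,d\mu^{(1)}+\sfh\sum_{\alpha>0}\Delta(\cK_\alpha)\frac{d\alpha}\alpha\Bigr)Y\label{eq:dyn}
\end{align}
are compatible \cite{FMTV}. Call $\mu\in\cC$ {\it generic} if the $\alpha_i(\mu)$ are linearly independent over $\IQ$. In a weight space of $V_1\otimes V_2$, the eigenspaces of $\mu^{(1)}$ are then the $V_1[\nu_1]\otimes V_2[\nu_2]$. So Proposition \ref{ss:can} applies to \eqref{eq:dkz}, with $A_0=\sfh\Omega_0$. It gives a Stokes matrix $S(\mu)$ which is entire in $\sfh$. By part (3) applied to direct sums, $S(\mu)$ is natural in $V_1$ and $V_2$.

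We shall prove identities for $S$ when $\sfh\in\iota\IR$, and extend them by analytic continuation. On $\operatorname{Re}z>0$, the function $Z=z^{-\sfh\Omega_0}e^{-z\mu^{(1)}}Y$ satisfies $Z'=BZ$, where
\begin{equation}\label{eq:B}
B(z)=\frac\sfh z\sum_{\alpha\in\Phi}e^{-z\alpha(\mu)}\Ad(z^{-\sfh\Omega_0})\,\Omega_\alpha .
\end{equation}
In a weight basis, $\Ad(z^{-\sfh\Omega_0})$ multiplies each matrix entry by $z^{\sfh r}$ for some real $r$. If $\sfh\in\iota\IR$, these factors are bounded, and so are the exponentials on a vertical line. Hence $Z_\pm\to1$ as $z\to x\pm\iota\infty$, for any $x>0$. It follows that the propagator $\cU_\mu$ of $B$ is bounded on this line, and that
\begin{equation}\label{eq:scat}
S(\mu)=\lim_{T\to\infty}\cU_\mu(x+\iota T,x-\iota T)\qquad(\sfh\in\iota\IR).
\end{equation}

\subsection{Flatness}\label{ss:flat}

\begin{proposition}
The matrices $S(\mu)$ are the values of a single operator $S$ on $\Sol_\sfh(V_1)\otimes\Sol_\sfh(V_2)$, which is entire in $\sfh$. It has the form $S=\sum_{\gamma\in Q_+}S_\gamma$, where $S_\gamma$ has weight $(-\gamma,\gamma)$ and $S_0=1$.
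\end{proposition}
\begin{proof}
Let $\sfh\in\iota\IR$. By \eqref{eq:C} and \eqref{eq:dyn},
\[
d_\mu Z=\sfh\Bigl(\sum_{\alpha>0}\bigl(\cK_\alpha^{(1)}+\cK_\alpha^{(2)}\bigr)\frac{d\alpha}\alpha+\sum_{\alpha\in\Phi}e^{-z\alpha}\Ad(z^{-\sfh\Omega_0})\,\Omega_\alpha\frac{d\alpha}\alpha\Bigr)Z.
\]
Take $z=1\pm\iota T$, and restrict to the segment between generic points $\mu,\mu'$. The second sum is bounded, and integration by parts gives it a primitive which is $O(1/T)$. By Lemma \ref{ss:avg}, the propagator along the segment tends to $\mathcal P\otimes\mathcal P$, where $\mathcal P$ is the parallel transport of $\nabla$. The holonomy around $[1-\iota T,1+\iota T]\times[\mu,\mu']$ is trivial, so \eqref{eq:scat} gives
\[
S(\mu')\,(\mathcal P\otimes\mathcal P)=(\mathcal P\otimes\mathcal P)\,S(\mu).
\]
This extends to all $\sfh$, and proves the first claim. If $\gamma$ is in the root lattice but not in $Q_+$, then $\gamma(\mu)<0$ for some generic $\mu$. The second claim therefore follows from Proposition \ref{ss:can} (2).
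\end{proof}

\subsection{The Yang--Baxter equation}\label{ss:yb}

\begin{proposition}
On the tensor product of three real modules, and for all $\sfh$,
\[
S^{23}\Bigl(\sum_\gamma q^{t_\gamma^{(2)}}S_\gamma^{13}\Bigr)S^{12}=S^{12}\Bigl(\sum_\gamma q^{-t_\gamma^{(2)}}S_\gamma^{13}\Bigr)S^{23}.
\]
\end{proposition}
\begin{proof}
Let $\sfh\in\iota\IR$, and let $\mu$ be generic. The connection
\[
d-\sum_a\mu^{(a)}dz_a-\sfh\sum_{a<b}\Omega^{ab}\,d\log(z_a-z_b)
\]
is flat. Restrict it to $z_a=-a+\iota y_a$, $(y_1,y_2,y_3)\in\IR^3$. For $a<b$, write $z_{ab}=z_{ba}=z_a-z_b$, which has positive real part. The gauge transformation by $\prod_{a<b}z_{ab}^{\sfh\Omega_0^{ab}}\exp(\sum_az_a\mu^{(a)})$ turns the connection form into
\begin{equation}\label{eq:form}
\sum_{a<b}\Ad\bigl(e^{\sfh\theta_{ab}\Omega_0^{ac}}\bigr)B^{ab}(z_{ab})\,dz_{ab},\qquad\theta_{ab}=\log z_{bc}-\log z_{ac},
\end{equation}
where $c$ is the remaining index. Here we used $[\Omega_0^{ac}+\Omega_0^{bc},\Omega_\alpha^{ab}]=0$.

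Consider the hexagon whose vertices are the permutations of $(-T,0,T)$. Its boundary gives two paths from $(-T,0,T)$ to $(T,0,-T)$, with equal holonomy. The first exchanges the coordinates $12,13,23$ in this order, and the second exchanges $23,13,12$.

Parametrise an edge exchanging $a<b$ by $y=y_a-y_b\in[-T,T]$. Along it, $|y_a-y_c|$ and $|y_b-y_c|$ lie in $[T,2T]$ and move at speed $1/2$. Therefore
\[
\theta_{ab}=\theta+O\bigl((1+|y|)/T\bigr),\qquad d\theta_{ab}/dy=O(1/T).
\]
The constant $\theta$ is $-\pi\iota$ on the middle edge of the first path, $\pi\iota$ on the middle edge of the second, and $0$ on the other four edges.

Compare \eqref{eq:form} with $\Ad(e^{\sfh\theta\Omega_0^{ac}})B^{ab}(z_{ab})\,dz_{ab}$, whose propagator is bounded independently of $T$. Both forms are $O(1/(1+|y|))\,dy$. Each entry of their difference is a finite sum of terms $e^{\iota\kappa y}g(y)\,dy$, where $\kappa\ne0$ is real and independent of $T$, and
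\[
g=O(1/T),\qquad g'=O\bigl(T^{-1}(1+|y|)^{-1}\bigr).
\]
Integration by parts gives a primitive which is $O(T^{-1}\log T)$. So Lemma \ref{ss:avg} applies with $\epsilon=O(T^{-1}\log^2T)$. By \eqref{eq:scat}, the holonomy of the edge tends to $\Ad(e^{\sfh\theta\Omega_0^{ac}})S^{ab}$. The claim follows since $\Ad(q^{\mp\Omega_0^{12}})S_\gamma^{13}=q^{\pm t_\gamma^{(2)}}S_\gamma^{13}$.
\end{proof}

\section{The quantum group action}\label{s:action}

\subsection{The operators $E_i$ and $F_i$}\label{ss:EF}
When $i$ is fixed, we write $\eta=d_i\sfh$. Let $u_i$ be a highest weight vector of $L(\omega_i)$, regarded as a constant flat section. The flat sections of weight $\omega_i-\alpha_i$ are the multiples of $u_i'=\alpha_i^\eta f_iu_i$. For a real module $V$, define operators of weights $\pm\alpha_i$ on $\Sol_\sfh(V)$ by
\begin{equation}\label{eq:EF}
\begin{aligned}
S_{\alpha_i}(u_i\otimes\psi)&=(q_i-q_i^{-1})\;u_i'\otimes E_i\psi,\\
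S_{\alpha_i}(\psi\otimes u_i')&=(q_i-q_i^{-1})\;F_i\psi\otimes u_i .
\end{aligned}
\end{equation}
They are meromorphic in $\sfh$ and natural in $V$.

\subsection{Computation in rank one}\label{ss:one}
For a generic $\mu$ with $\alpha_i(\mu)=1$, let $S^i$ be the Stokes matrix of \eqref{eq:ode} with $U=\mu^{(1)}$ and $A=\sfh(\Omega_0+\Omega_{\alpha_i}+\Omega_{-\alpha_i})$. Set
\begin{equation}\label{eq:eps}
\varepsilon(k,l)=[l]_i\,\frac{\Gamma(1+l\eta)}{\Gamma(1+k\eta)}=\frac1{q_i-q_i^{-1}}\cdot\frac{2\pi\iota\,l\eta}{\Gamma(1+k\eta)\Gamma(1-l\eta)}.
\end{equation}

\begin{lemma}
Let $v_0$ be a weight vector with $e_iv_0=0$ and $h_iv_0=mv_0$, $m\in\IR$. Put $v_k=f_i^kv_0/k!$ and $l=m-k+1$. If $k\geqslant1$ and $v_k\neq0$, then
\begin{align*}
S^i_{\alpha_i}(u_i\otimes v_k)&=(q_i-q_i^{-1})\,\varepsilon(k,l)\;f_iu_i\otimes v_{k-1},\\
S^i_{\alpha_i}(v_{k-1}\otimes f_iu_i)&=(q_i-q_i^{-1})\,\varepsilon(l,k)\;v_k\otimes u_i .
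\end{align*}
\end{lemma}
\begin{proof}
The two vectors in each line span a subsystem of rank two. With the vector on the left taken first, the matrices $a_{11}-A$ are
\[
\eta\begin{pmatrix}0&-k\\-l&l-k\end{pmatrix}\qquad\text{and}\qquad\eta\begin{pmatrix}0&-l\\-k&k-l\end{pmatrix}.
\]
Their eigenvalues are $l\eta,-k\eta$ and $k\eta,-l\eta$. Apply Lemma \ref{ss:two}.
\end{proof}

For example, let $\Lambda$ be real with $m=\Lambda(h_i)\notin\IZ$, and let $w_0$ span the highest weight space of $M^\vee(\Lambda)$. The flat sections of weight $\Lambda-k\alpha_i$ are the multiples of $\bw_k=\alpha_i^{\eta k(m-k+1)}f_i^kw_0/k!$. On the weight space of $u_i\otimes\bw_k$ only the roots $\pm\alpha_i$ contribute to $\Omega$, so $S(\mu)=S^i$ there. Hence
\begin{equation}\label{eq:verma}
E_i\bw_k=\varepsilon(k,m-k+1)\,\bw_{k-1}.
\end{equation}

\subsection{The local monodromy}\label{ss:local}

\begin{proposition}
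Let $V$ be real and $i$--integrable, and let $\sfh\notin\IQ^\times$. For any $i$--string $v_0,\dots,v_m$, we have $E_i\Psi_iv_0=0=F_i\Psi_iv_m$ and, for $1\leqslant k\leqslant m$ and $l=m-k+1$,
\begin{equation}\label{eq:wall}
E_i\Psi_iv_k=\varepsilon(k,l)\,\Psi_iv_{k-1},\qquad F_i\Psi_iv_{k-1}=\varepsilon(l,k)\,\Psi_iv_k .
\end{equation}
In particular, $E_i,F_i$ are holomorphic at $\sfh=0$, with values $e_i,f_i$.
\end{proposition}
\begin{proof}
We may assume that $\sfh\in\iota\IR$. Since $\Psi_iu_i=u_i$ and $\Psi_if_iu_i=u'_i$, it suffices by Lemma \ref{ss:one} to show that, on a product of two real $i$--integrable modules,
\begin{equation}\label{eq:limit}
(\Psi_i\otimes\Psi_i)^{-1}S_{\alpha_i}(\Psi_i\otimes\Psi_i)=S^i_{\alpha_i}.
\end{equation}
Put $\mu_t=tp_i+h_i/2$. For all large $t$ outside a countable set, this is a generic point of $\cC$ with $\alpha_i(\mu_t)=1$. We let $t\to\infty$ through such values.

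Let $B_0$ be the sum of the terms $\alpha=\pm\alpha_i$ in \eqref{eq:B}. It does not depend on $t$, its propagator is bounded on $z=1+\iota y$, and it computes $S^i$ as in \eqref{eq:scat}. Conjugation by $\exp(tp_i^{(1)})$ fixes $B_0$. It turns the entries of $B-B_0$ into fixed multiples of $e^{-\iota y\alpha(\mu_t)}z^{\sfh r-1}$, with $r$ real and $\alpha(p_i)\ne0$. On each half--line $\pm y\geqslant0$, these have primitives which are $O(t^{-1}(1+|y|)^{-1})$. Lemma \ref{ss:avg} applies with $\epsilon=O(1/t)$, uniformly in the length of the interval. As the conjugation fixes the component of weight $(-\alpha_i,\alpha_i)$, we get
\[
S_{\alpha_i}(\mu_t)=S^i_{\alpha_i}+O(1/t).
\]

On a real module, $\cK=\sum_{\alpha>0}\cK_\alpha$ is scalar on each weight space, and flat sections satisfy $\psi(t\mu)=t^{\sfh\cK}\psi(\mu)$. Hence
\[
(\Psi_iv)(\mu_t)=G_i(1/t)\,t^{\sfh(\cK-\cK_{\alpha_i})}v,\qquad G_i(1/t)=1+O(1/t).
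\]
The operator $\cK-\cK_{\alpha_i}$ is a real constant on each $i$--string, because $c(\nu)-c(\nu-k\alpha_i)=2d_ik(m-k+1)$ when $\nu(h_i)=m$. So $t^{\sfh(\cK-\cK_{\alpha_i})}$ is a scalar of modulus one on each string. Its tensor square commutes with $S^i$, which preserves tensor products of strings. Evaluated at $\mu_t$, the left side of \eqref{eq:limit} is therefore $S^i_{\alpha_i}+O(1/t)$. It does not depend on $t$, which proves \eqref{eq:limit}.
\end{proof}

\begin{corollary}
On $\Sol_\sfh(V)$, the identities $\sfM_i=T_i$ and $\sfM_iE_i\sfM_i^{-1}=-F_iK_i$ hold as identities of meromorphic functions of $\sfh$.
\end{corollary}
\begin{proof}
Let $\sfh\notin\IQ$, $g(n)=\prod_{j=1}^n\Gamma(1+j\eta)$ and $\bv_k=g(k)g(m-k)\Psi_iv_k$. Then \eqref{eq:wall} reads $E_i\bv_k=[m-k+1]_i\bv_{k-1}$ and $F_i\bv_{k-1}=[k]_i\bv_k$. By \cite[Prop.~5.2.2]{L},
\[
T_i\bv_k=(-1)^{m-k}q_i^{(m-k)(k+1)}\bv_{m-k}.
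\]
Since $g(k)g(m-k)$ is invariant under $k\mapsto m-k$, Lemma \ref{ss:wall} gives the same formula for $\sfM_i$. The second identity follows from this formula.
\end{proof}

\subsection{Relations}\label{ss:rel}
Put $\Delta_\pm(E_i)=E_i\otimes1+K_i^{\pm1}\otimes E_i$.

\begin{proposition}
On the flat sections of real modules,
\begin{gather}
[E_i,F_j]=\delta_{ij}\,\frac{K_i-K_i^{-1}}{q_i-q_i^{-1}},\label{eq:comm}\\
S\,\Delta_+(E_i)=\Delta_-(E_i)\,S.\label{eq:int}
\end{gather}
\end{proposition}
\begin{proof}
Write $c_i=q_i-q_i^{-1}$. Apply Proposition \ref{ss:yb} to $u_i\otimes\psi\otimes u_j'$, and take the component along $u_i'\otimes\Sol_\sfh(V)\otimes u_j$. The middle factor contributes only through $\gamma=0$ and, if $i=j$, through $\gamma=\alpha_i$. Since $\varepsilon(1,1)=1$, we have $S_{\alpha_i}(u_i\otimes u_i')=c_i\,u_i'\otimes u_i$. Thus
\[
c_ic_j\,F_jE_i+\delta_{ij}c_iK_i=c_ic_j\,E_iF_j+\delta_{ij}c_iK_i^{-1},
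\]
which is \eqref{eq:comm}. For \eqref{eq:int}, apply the same proposition to $u_i\otimes\psi_1\otimes\psi_2$, and take the coefficient of $u_i'$ in the first factor.
\end{proof}

\subsection{Divided powers}\label{ss:div}

\begin{proposition}
Let $V$ be a real module, and let $\sfh_0\in\IC\setminus\IQ_{\geqslant0}$.
\begin{enumerate}
\item Each $E_i^{(r)}$ is holomorphic at $\sfh_0$. For $V=M^\vee(\lambda)$, its value at $\sfh_0$ is a real--analytic function of the real weight $\lambda$.
\item If $V$ is $i$--integrable, each $F_i^{(r)}$ is holomorphic at $\sfh_0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose a real $\Lambda$ such that $m=\Lambda(h_i)$ satisfies
\begin{equation}\label{eq:m}
m\notin\IZ,\qquad (m-j)d_i\sfh_0\notin\IZ\quad\text{for all }j\in\IZ.
\end{equation}
With $\bw_r$ as in \ref{ss:one}, define entire operators $X_r$ by $S_{r\alpha_i}(\bw_0\otimes\psi)=\bw_r\otimes X_r\psi$. Apply \eqref{eq:int} to $\bw_0\otimes\psi$, and take the coefficient of $\bw_{r-1}$. By \eqref{eq:verma},
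\[
q_i^mX_{r-1}E_i=\varepsilon(r,m-r+1)X_r+q_i^{2r-2-m}E_iX_{r-1}.
\]
We have $X_0=1$ and $q_i^m-q_i^{2r-2-m}=q_i^{r-1}(q_i-q_i^{-1})[m-r+1]_i$. Induction and the reflection formula for $\Gamma$ give
\[
X_r=q_i^{r(r-1)/2}\prod_{k=1}^r\frac{2\pi\iota\,k\eta}{\Gamma(1-k\eta)\,\Gamma(1+(m-k+1)\eta)}\cdot E_i^{(r)}.
\]
The scalar factor does not vanish at $\sfh_0$, by \eqref{eq:m} and because $kd_i\sfh_0\notin\IZ_{\geqslant0}$. Since $X_r$ is analytic in $\lambda$ by Proposition \ref{ss:can}, this proves (1). By Corollary \ref{ss:local}, $F_i^{(r)}$ equals $\pm\sfM_iE_i^{(r)}\sfM_i^{-1}$ times a power of $q$ on each weight space, which proves (2).
\end{proof}

\section{Singular vectors}\label{s:sing}

Throughout this section, $\sfh$ is a fixed element of $\IC\setminus\IQ_{\geqslant0}$.

\subsection{Persistent degrees}\label{ss:pers}
A flat section of a real module is {\it singular} if it is a non--zero weight vector killed by $E_i^{(r)}$ for all $i$ and $r\geqslant1$. Call $\gamma\in Q_+\setminus\{0\}$ {\it persistent} if $\Sol_\sfh(M^\vee(\Lambda))$ has a singular vector of weight $\Lambda-\gamma$ for every real $\Lambda$.

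The existence of such a vector is expressed by the vanishing of minors which are real--analytic in $\Lambda$. So if $\gamma$ is not persistent, there is no such vector for almost every real $\Lambda$.

\subsection{A linkage principle}\label{ss:link}

\begin{proposition}
Let $V\subseteq M^\vee(\lambda)$ be a real module, and $\psi\in\Sol_\sfh(V)$ a singular vector of weight $\nu$. Assume that no $\beta$ with $0<\beta\leqslant\lambda-\nu$ is persistent. Then
\[
\tfrac\sfh2\,\bigl(c(\lambda)-c(\nu)\bigr)\in\IZ_{\geqslant0}.
\]
\end{proposition}
\begin{proof}
Almost every real $\Lambda$ has the following two properties.
\begin{itemize}
\item[(a)] $\Sol_\sfh(M^\vee(\Lambda))$ has no singular vector of weight $\Lambda-\beta$ with $0<\beta\leqslant\lambda-\nu$.
\item[(b)] $\sfh\bigl((\Lambda,\beta)+\frac12(c(\nu+\beta)-c(\lambda))\bigr)\notin\IZ$ for all $\beta\in Q_+\setminus\{0\}$.
\end{itemize}
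Fix such a $\Lambda$, and put $\xi=\bw_0\otimes\psi$, where $\bw_0$ is the highest weight section.

We first show that $S\xi=\xi$. By \eqref{eq:int}, $S\Delta_+(E_i^{(r)})=\Delta_-(E_i^{(r)})S$, where
\[
\Delta_\pm(E_i^{(r)})=\sum_{a+b=r}q_i^{\pm ab}E_i^{(a)}K_i^{\pm b}\otimes E_i^{(b)}.
\]
This identity holds at our value of $\sfh$ by Proposition \ref{ss:div}. Both operators $\Delta_\pm(E_i^{(r)})$ kill $\xi$, so $\Delta_-(E_i^{(r)})$ kills $S\xi-\xi=\sum_{0<\beta\leqslant\lambda-\nu}S_\beta\xi$. Suppose that $\beta>0$ is minimal with $S_\beta\xi\ne0$. Taking the component of weight $\Lambda-\beta+r\alpha_i$ in the first factor gives $(E_i^{(r)}\otimes1)S_\beta\xi=0$ for all $i$ and $r\geqslant1$. This contradicts (a).

Now evaluate $\xi$ at a generic $\mu$. The functions $y_\pm=H_\pm(z)\xi$ tend to $\xi$ at infinity in $\IH_\pm$, and satisfy
\begin{equation}\label{eq:y}
y'=\Bigl(\mu^{(1)}-\Lambda(\mu)+\frac\sfh z\bigl(\Omega-(\Lambda,\nu)\bigr)\Bigr)y .
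\end{equation}
They agree for $z>0$ because $S\xi=\xi$. For $z<0$, their difference is a solution of \eqref{eq:y}, so it equals
\[
H_+(z)\,z^{\sfh(\Omega_0-(\Lambda,\nu))}e^{z(\mu^{(1)}-\Lambda(\mu))}\zeta
\]
for a constant vector $\zeta$. As $z\to-\infty$, the last two operators fix the component of $\zeta$ with first weight $\Lambda$, and make the other components grow exponentially. The difference tends to zero, so $\zeta=0$.

Thus $y_\pm$ glue to a single--valued solution $y$ on $\IC^\times$ which is bounded at infinity. The point $0$ is a regular singularity, so $y$ is a non--zero polynomial in $1/z$, say of degree $N$. Its top coefficient is an eigenvector of $\sfh(\Omega-(\Lambda,\nu))$ with eigenvalue $-N$. By \ref{ss:km}, the eigenvalues of $2\Omega$ on this weight space have the form $c(\Lambda+\nu+\beta)-c(\Lambda)-c(\lambda)$ with $\beta\in Q_+$. Therefore
\[
-N=\sfh\Bigl((\Lambda,\beta)+\tfrac12\bigl(c(\nu+\beta)-c(\lambda)\bigr)\Bigr),
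\]
and (b) forces $\beta=0$.
\end{proof}

\subsection{Absence of singular vectors}\label{ss:none}

\begin{proposition}
No element of $Q_+\setminus\{0\}$ is persistent.
\end{proposition}
\begin{proof}
Suppose that $\gamma$ is persistent, of minimal height. It is not a multiple of a simple root. Indeed, \eqref{eq:eps} and \eqref{eq:verma} give
\[
E_i^{(r)}\bw_r=\prod_{k=1}^r\frac{(m-k+1)\,\Gamma(1-k\eta)}{k\,\Gamma(1-(m-k+1)\eta)}\cdot\bw_0,
\]
which is non--zero if $m$ satisfies \eqref{eq:m} with $\sfh_0=\sfh$.

Let $\Lambda$ be real with $\Lambda(h_i)=0$, and let $\psi\in\Sol_\sfh(M^\vee(\Lambda))$ be singular of weight $\Lambda-\gamma$. The embedding $M(\Lambda-\alpha_i)\subset M(\Lambda)$ has an $i$--integrable quotient. Dually, there is a morphism $\pi_i\colon M^\vee(\Lambda)\to M^\vee(\Lambda-\alpha_i)$ with an $i$--integrable kernel. If $\pi_i\psi\ne0$, it is singular, and Proposition \ref{ss:link} applies to it by minimality of $\gamma$. Since $c(\Lambda-\alpha_i)=c(\Lambda)$, we obtain
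\begin{equation}\label{eq:dich}
\pi_i\psi=0\qquad\text{or}\qquad\sfh\Bigl((\Lambda+\rho,\gamma)-\tfrac12(\gamma,\gamma)\Bigr)\in\IZ_{\geqslant0}.
\end{equation}

As $\gamma\notin\IZ\alpha_i$, we can choose $\Lambda$ with $\Lambda(h_i)=0$ for which the second alternative fails. Then $\psi$ is a flat section of the $i$--integrable module $\ker\pi_i$. By Corollary \ref{ss:local} and Proposition \ref{ss:div}, $\sfM_i\psi$ is given by \eqref{eq:T}, so
\[
\sfM_i\psi=\sum_{a-b=\gamma(h_i)}(-q_i)^bE_i^{(a)}F_i^{(b)}\psi .
\]
On a weight space with integral $h_i$--weight, $E_i^{(a)}F_i^{(b)}$ is a $\IZ[q^{\pm1}]$--combination of the $F_i^{(b-t)}E_i^{(a-t)}$, $0\leqslant t\leqslant\min(a,b)$ \cite[\S23.1.3]{L}. It therefore kills $\psi$ when $a>b$. Since $\sfM_i$ is invertible, $\gamma(h_i)\leqslant0$.

This holds for every $i$, so $(\gamma,\gamma)\leqslant0$, and $(\rho,\gamma)-\frac12(\gamma,\gamma)$ is a positive integer. Now take $\Lambda=0$. Since $\sfh\notin\IQ_{\geqslant0}$, the second alternative in \eqref{eq:dich} fails. Hence $\psi$ takes values in $\bigcap_i\ker\pi_i=L(0)$, which has no weight $-\gamma$. This is a contradiction.
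\end{proof}

\begin{corollary}
If $\lambda$ is dominant integral, every singular vector in $\Sol_\sfh(L(\lambda))$ has weight $\lambda$.
\end{corollary}
\begin{proof}
For any other weight $\nu$ of $L(\lambda)$, $c(\lambda)-c(\nu)$ is a positive integer \cite[Prop.~11.4]{K}. By Proposition \ref{ss:link}, a singular vector of weight $\nu$ would force $\sfh\in\IQ_{\geqslant0}$.
\end{proof}

\section{Proof of the monodromy theorem}\label{s:proof}

An integrable module in $\cO$ is canonically $\bigoplus_\lambda\operatorname{Hom}_\g(L(\lambda),V)\otimes L(\lambda)$, with $\lambda$ dominant integral \cite[Thm.~10.7]{K}. It is therefore enough to treat $V=L(\lambda)$.

\subsection{Duality}\label{ss:dual}
Each $\cK_\alpha$ is symmetric for the contravariant form of $V$. This form therefore gives a constant, non--degenerate pairing between $\Sol_\sfh(V)$ and $\Sol_{-\sfh}(V)$.

\begin{lemma}
The operators $E_i^{(r)},F_i^{(r)}$ on $\Sol_\sfh(V)$ are the transposes of $F_i^{(r)},E_i^{(r)}$ on $\Sol_{-\sfh}(V)$. All of them are entire.
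\end{lemma}
\begin{proof}
By uniqueness, the inverse transpose of $G_i(x)x^{\sfh\cK_{\alpha_i}}$ is the corresponding solution for $-\sfh$. So the maps $\Psi_i$ identify the pairing with the contravariant form. By \eqref{eq:eps} and \eqref{eq:wall}, $E_i$ at $\sfh$ acts on $v_k$, and $F_i$ at $-\sfh$ acts on $v_{k-1}$, as the same multiple
\[
\frac{\pi\eta}{\sin\pi\eta}\cdot\frac1{\Gamma(1+k\eta)\Gamma(1-l\eta)}
\]
of $e_i$ and $f_i$ respectively. The operators $e_i,f_i$ are mutually transpose, and strings of different lengths are orthogonal. Since $[r]_i!$ is even in $\sfh$, the first claim follows.

The divided powers are holomorphic at every $\sfh\notin\IQ_{>0}$, by Propositions \ref{ss:local} and \ref{ss:div}. By transposition they are also holomorphic at every $\sfh\notin\IQ_{<0}$.
\end{proof}

\subsection{Proof of Theorem \ref{ss:main} (1) and (2)}
Let $\mathbb K$ be the field of meromorphic functions of $\sfh$, which contains $\IQ(v)$ via $v\mapsto q$. The operators $E_i,F_i$ act on the graded space $\mathbb K\otimes V$ and satisfy \eqref{eq:comm}. They specialise to $e_i,f_i$ at $\sfh=0$. Hence the $F_i$ generate $\mathbb K\otimes V$ from its highest weight line, and no non--zero vector of lower weight is killed by all the $E_i$.

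These properties determine the module. It is the quotient of the universal highest weight module for the relations \eqref{eq:comm} by its largest proper graded submodule. The module $\mathbb K\otimes\mathbf V(\lambda)$ has the same properties, so
\begin{equation}\label{eq:iso}
\mathbb K\otimes_{\IQ(v)}\mathbf V(\lambda)\cong\mathbb K\otimes V.
\end{equation}
We normalise this isomorphism to match the highest weight vectors. By Lemma \ref{ss:dual}, the integral form of the quantum group preserves the vectors which are entire in $\sfh$. Specialising gives (1). Both sides of the identity $\sfM_i=T_i$ of Corollary \ref{ss:local} are now known to be entire, which gives (2).

\subsection{Proof of Theorem \ref{ss:main} (3)}
The lattice of \ref{ss:qg} is mapped to entire vectors by \eqref{eq:iso}. For every $\sfh$ we thus get a morphism $V_q(\lambda)\to\Sol_\sfh(V)$, which is non--zero on the highest weight line. The two modules have the same character.

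Let $\sfh\notin\IQ_{<0}$. Then $\Sol_{-\sfh}(V)$ has no singular vector of weight $\nu\ne\lambda$. This is Corollary \ref{ss:none} if $\sfh\neq0$, and is clear if $\sfh=0$. By Lemma \ref{ss:dual}, each weight space of $\Sol_\sfh(V)$ of weight $\nu\ne\lambda$ is spanned by the images of the $F_i^{(r)}$, $r\geqslant1$. So the morphism is surjective, and hence an isomorphism.

If $\sfh\notin\IQ_{>0}$, this shows that $\Sol_{-\sfh}(V)\cong V_{q^{-1}}(\lambda)$. Lemma \ref{ss:dual} and the bar involution then give $\Sol_\sfh(V)\cong V_q(\lambda)^\vee$.\qed

\subsection{Dependence on the sign of $\sfh$}\label{ss:sharp}

\begin{proposition}
For the adjoint representation of $\mathfrak{sl}_3$, with $d_i=1$, the equivariant monodromies at $\sfh=1/3$ and $\sfh=-5/3$ are inequivalent, although $q=e^{\pi\iota/3}$ in both cases.
\end{proposition}
\begin{proof}
The two modules are $V_q(\lambda)$ and $V_q(\lambda)^\vee$, with $\lambda=\omega_1+\omega_2$. The canonical map between them is an isomorphism on the non--zero weight spaces, since these weights are conjugate to $\lambda$. It therefore suffices to show that the spaces of $\mathcal B_W$--invariants of weight zero have different dimensions.

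On weight zero, \eqref{eq:T} reads $T_i=1-qF_iE_i$. Moreover, $F_i$ is injective on weight $\alpha_i$, where $E_iF_i=[2]=1$. So the invariants of weight zero are the vectors killed by $E_1$ and $E_2$. There are no non--zero ones in $V_q(\lambda)^\vee$. In $V_q(\lambda)$, the non--zero vector $(F_1F_2-F_2F_1)v_\lambda$ is one, because $[2]=1$.
\end{proof}

At $\sfh=1/3$, the invariant flat section is $\psi(\mu)=\mu\in\h$.

\section{Specialisation of the formal equivalence}\label{s:formal}

\subsection{The formal equivalence}\label{ss:recall}
Let $\hbar=2\pi\iota\sfh$ be formal. The equivalence of braided Coxeter categories in \cite[\S22.1]{AT} attaches a $U_\hbar\g$--module $H(V)$ to an integrable $V\in\cO$. For each maximal nested set $\cF$, it gives a weight--preserving isomorphism $H(V)\to V[\![\hbar]\!]$. Composing with the De Concini--Procesi solution $\Psi_\cF$ identifies $H(V)$ with the formal flat sections of $\nabla$, independently of $\cF$. Let $E'_i,F'_i$ be the resulting action of the generators on formal flat sections.

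Write $X\doteq X'$ if $X$ and $X'$ agree up to a factor $q^a$, $a\in\IC$, on each weight space, or on each tensor product of weight spaces. Such factors absorb the choice of conventions for $U_\hbar\g$. We use two properties of the equivalence, namely its compatibility with the braidings and with the local monodromies.
\begin{itemize}
\item[(a)] The $R$--matrix acts on formal flat sections as $\sfF^{21}q^\Omega\sfF^{-1}$. Here $\sfF$ is one of the differential twists $\sfF_\pm=Y_\pm^{-1}Y_0$ of \cite[\S13]{AT}, and $Y_0=(1+O(z))z^{\sfh\Omega}$ is the solution of \eqref{eq:dkz} normalised at $0$.
\item[(b)] The $i$th quantum Weyl group operator maps $u_i$ to $-u_i'$, up to a factor $q^a$.
\end{itemize}
For (b), take $\cF$ containing $\{i\}$, so that $\Psi_\cF$ maps $u_i,f_iu_i$ to $u_i,u_i'$. The formal solutions $Y_\pm$ in (a) are characterised by $H_\pm\to1$. They are the Taylor series of ours, because the convergence in Proposition \ref{ss:can} is locally uniform in $\sfh$.

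\subsection{Comparison}\label{ss:compare}

\begin{theorem}
As Taylor series at $\sfh=0$, $E'_i\doteq E_i$ and $F'_i\doteq F_i$.
\end{theorem}
\begin{proof}
We first express the $R$--matrix through $S$, as in \cite{TX}. If $Y$ solves \eqref{eq:dkz} on $V_2\otimes V_1$, then $Y^{21}(-z)\exp z(\mu^{(1)}+\mu^{(2)})$ solves it on $V_1\otimes V_2$. On $\IH_\pm$, this substitution takes $Y_0$ to $Y_0\,q^{\mp\Omega}$ and $Y_\mp$ to $Y_\pm\,q^{\mp\Omega_0}$. Hence $\sfF_\mp^{21}=q^{\pm\Omega_0}\sfF_\pm q^{\mp\Omega}$. Since $S=\sfF_+\sfF_-^{-1}$, we get
\[
\sfF_-^{21}q^\Omega\sfF_-^{-1}=q^{\Omega_0}S,\qquad\sfF_+^{21}q^\Omega\sfF_+^{-1}=S^{21}q^{\Omega_0}.
\]
In either case, the simple root components of (a) give
\[
(q_i-q_i^{-1})\,F'_i\otimes E'_i\doteq S_{\alpha_i}.
\]
Write $F'_iu_i=\kappa u_i'$, so that $E_i'u'_i=\kappa^{-1}u_i$. Comparison with \eqref{eq:EF} gives $\kappa E'_i\doteq E_i$ and $\kappa^{-1}F'_i\doteq F_i$. The quantum Weyl group operator maps $u_i$ to $-F_i'u_i$, up to a power of $q$. So (b) gives $\kappa\doteq1$.
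\end{proof}

The following is the statement conjectured in \cite[\S1.2]{AT}.

\begin{corollary}
Identify each $H(V)$ with the formal flat sections, for $\g$ and for each of its diagrammatic subalgebras. Then all the data of the equivalence of \cite{AT} on integrable modules converge near $\sfh=0$. On each weight space they continue analytically to the complement of a discrete subset of $\IQ^\times$. The equivalence therefore specialises to every $\sfh\notin\IQ$.
\end{corollary}
\begin{proof}
It suffices to consider irreducible modules and their tensor products. The generators act by entire functions, by the theorem above and Lemma \ref{ss:dual}. Under our identification, the tensor structure of $H$ is $\sfF^{-1}$. The isomorphisms relating $H$ to restriction are quotients of the solutions $\Psi_\cF$, by vertical factorisation \cite[\S14.2]{AT}.

The remaining data are thus built from entire functions and from the normalised solutions at regular singular points which define $Y_0$, $\Psi_\cF$ and the KZ associator. The residues at these points are $\sfh$ times a tensor $\Omega$, or $\sfh$ times the sum of the $\cK_\alpha$ over the positive roots of a subdiagram. By \ref{ss:km}, their eigenvalues on a weight space differ by elements of $\sfh\IZ$. So the normalised solutions are holomorphic and invertible outside a discrete subset of $\IQ^\times$. The identities which these data satisfy formally persist by analytic continuation.
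\end{proof}

\end{document}
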